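\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\allowdisplaybreaks[2]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\p}{\mathsf p}
\newcommand{\m}{\mathsf m}
\newcommand{\e}{\mathsf e}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\bd}{\mathbf d}
\newcommand{\bk}{\mathbf k}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\jb}[1]{\langle #1\rangle}
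\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Triviality of white noise dynamics for NLS]{Triviality of white noise dynamics for supercritical nonlinear Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider nonlinear Schr\"odinger equations on $\T^d$ with white noise data and a frequency cutoff in the nonlinearity. The nonlinearity is any combination of Wick powers, the cubic one being excluded when $d=1$, and its coefficients may depend on the cutoff in any way. It is shown that every stochastically continuous limit of the solutions is Gaussian, and that the only such limit in probability is the linear flow. Thus no choice of coupling constants produces an interacting white noise flow. We also determine the limit on the natural time scale, for all weak couplings and all times. Its covariance solves a closed equation which interpolates between wave kinetic damping and Kraichnan's direct interaction equation.
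\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{White noise and regularized flows}
Let $\mu$ be the complex white noise on $\T^d=(\R/2\pi\Z)^d$, i.e.\ the law of $u=\sum_{k\in\Z^d}u_ke^{ik\cdot x}$ with independent standard complex Gaussians $u_k$. It is supported on $H^s$, $s<-d/2$. Fix a smooth real function $\rho$ supported in $[-1,1]^d$ with $\rho(0)=1$, and let $\rho_N$ be the Fourier multiplier $\rho(k/N)$. Fix also a finite set $\cI$ of integers $r$ such that
\[
n_r:=d(r-1)\ge2 .
\]
This allows every $r\ge2$ if $d\ge2$, and every $r\ge3$ if $d=1$. We study
\begin{equation}\label{NLS}
i\partial_tu+\Delta u=\sum_{r\in\cI}\lambda_r\,\rho_N\big(:\!|\rho_Nu|^{2r-2}\rho_Nu\!:\big),\qquad u(0)\sim\mu .
\end{equation}
The Wick ordering is with respect to $\mu$. The coefficients $\lambda_r=\lambda_r(N)$ are \emph{arbitrary} real numbers, not all zero.

The modes outside $[-N,N]^d$ evolve linearly. The other modes form a finite dimensional Hamiltonian system which conserves $\sum|u_k|^2$. Hence \eqref{NLS} has a global flow preserving $\mu$ for each $N$. The question is whether the coefficients can be tuned so that these flows have a nonlinear limit as $N\to\infty$. Put
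\[
\gamma_r=\lambda_r^2N^{2n_r-2},\qquad
\ell_r=\begin{cases}\log N,&n_r=2,\\1,&n_r\ge3,\end{cases}\qquad
\kappa_N^2=\sum_{r\in\cI}\gamma_r\ell_r .
\]
Our main result is the following.

\begin{theorem}\label{thm1}
Let $s<-d/2$, and let $u$ solve \eqref{NLS}.

\smallskip\noindent{\rm(i)} If $\kappa_N\to0$, then $u(t)\to e^{it\Delta}u(0)$ in $L^2(\mu;H^s)$ for every $t$.

\smallskip\noindent{\rm(ii)} If $\kappa_N$ stays in a compact subset of $(0,\infty)$, then every subsequence has a further subsequence along which the finite dimensional distributions of $u$ in $H^s$ converge to those of a stationary Gaussian process. Along it, $u(t)$ does not converge in probability for any small $t\ne0$.

\smallskip\noindent{\rm(iii)} If $\kappa_N\to\infty$, then along no subsequence do the finite dimensional distributions of $|u_0(t)|$, the modulus of the zero mode, converge to those of a stochastically continuous process.

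\smallskip
In particular, every stochastically continuous subsequential limit of $u$ in finite dimensional distributions is Gaussian. If the convergence holds in probability at each time, then the limit is $e^{it\Delta}u(0)$.
\end{theorem}

Since (iii) concerns $|u_0|$, it cannot be repaired by a phase rotation or a translation, even a random one. It applies to all fixed coefficients, and hence to the Wick ordered cubic equation on $\T^2$ and quintic equation on $\T$. The word triviality is used as in quantum field theory: all continuum limits are Gaussian.

\subsection{The weak coupling limit}
Theorem \ref{thm1} rests on a description of the dynamics on its own time scale. Define $T=T(N)>0$ by
\begin{equation}\label{T}
\sum_{r\in\cI}\gamma_r\,(T+\ell_rT^2)=1 .
\end{equation}
The coupling is \emph{weak} if $N^2T\to\infty$, or equivalently if $\lambda_rN^{n_r-2}\to0$ for all $r$. Passing to a subsequence, we then assume
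\begin{equation}\label{weak}
N^2T\to\infty,\qquad T\to T_*\in[0,\infty],\qquad \gamma_rT\to\theta_r,\qquad \gamma_r\ell_rT^2\to\vartheta_r .
\end{equation}
Define a measure $\fm_r$ on $(0,\infty)$ by
\[
\fm_r=\begin{cases}
\dfrac{12}{\pi^2}\,\vartheta_r\,ds,& n_r=2,\\[2mm]
\dfrac{2\zeta(n_r-1)}{\zeta(n_r)}\,\vartheta_r\,ds,& n_r\ge3,\ T_*\in\{0,\infty\},\\[3mm]
\displaystyle 2\pi\theta_r\sum_{\substack{a,q\ge1\\ \gcd(a,q)=1}}q^{-n_r}\delta_{\pi a/(qT_*)},& n_r\ge3,\ 0<T_*<\infty .
\end{cases}
\]
For $\xi\in\R^d$, let $d_\xi\eta=d\eta_1\cdots d\eta_{2r-2}$ on the affine space $\{\eta_1-\eta_2+\dots+\eta_{2r-1}=\xi\}$. On this space, put
\[
\Omega(\eta)=|\eta_1|^2-|\eta_2|^2+\dots+|\eta_{2r-1}|^2-|\xi|^2,\qquad
\varrho(\eta)=\rho(\xi)^2\prod_i\rho(\eta_i)^2 .
\]
With $c_r=r!(r-1)!$, set
\begin{gather*}
\p_{r,\xi}=c_r\,\varrho\,\delta(\Omega)\,d_\xi\eta,\qquad
\Gamma(\xi)=\sum_rc_r\theta_r\int_0^\infty\!\!\int e^{-is\Omega}\varrho\,d_\xi\eta\,ds,\\
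\cK_r[C]_\xi(s)=\int C_{\eta_1}(s)\overline{C_{\eta_2}(s)}\cdots C_{\eta_{2r-1}}(s)\,\p_{r,\xi}(d\eta).
\end{gather*}
The measure $\p_{r,\xi}$ is finite and weakly continuous in $\xi$, as is clear in the coordinates \eqref{coord} below. The function $\Gamma$ is continuous, and $\Re\Gamma(\xi)=\pi\sum_r\theta_r\p_{r,\xi}(1)$.

\begin{theorem}\label{thm2}
Assume \eqref{weak}. The equation
\begin{equation}\label{DIA}
\partial_tC_\xi(t)=-\Gamma(\xi)C_\xi(t)-\sum_{r\in\cI}\int_{(0,t]}\cK_r[C]_\xi(s)\,C_\xi(t-s)\,\fm_r(ds),\qquad C_\xi(0)=1,
\end{equation}
taken in integrated form, has a unique bounded continuous solution for $t\ge0$. Let $k^1,\dots,k^J$ be distinct frequencies, which may depend on $N$, with $k^j/N\to\xi^j$. Then the processes
\[
X_{k^j}(t)=e^{i|k^j|^2Tt}\,u_{k^j}(Tt),\qquad t\in\R,
\]
converge jointly, in finite dimensional distributions, to independent stationary circular Gaussian processes. Moreover $\E[X_{k^j}(t)\overline{X_{k^j}(0)}]\to C_{\xi^j}(t)$ locally uniformly in $t\ge0$.
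\end{theorem}

Consider for example the cubic equation on $\T^2$ or the quintic equation on $\T$, with a single coefficient $\lambda>0$. If $N^{-1}\sqrt{\log N}\ll\lambda\ll1$, then $\fm_r=0$. The modes become Ornstein--Uhlenbeck processes, with the damping rate of wave kinetic theory. If $\lambda\ll N^{-1}\sqrt{\log N}$, then $\Gamma=0$ and exact resonances dominate. In this case \eqref{DIA} is the equilibrium form of Kraichnan's direct interaction equation \cite{K}. At the crossover both terms are present. Case (ii) of Theorem \ref{thm1} is $\lambda\sim(N\sqrt{\log N})^{-1}$.

\subsection{Invariance of white noise for Hamiltonian PDE}
White noise is invariant for KdV on the circle \cite{QV,O} and on the line \cite{KMV}. Oh, Quastel and Valk\'o \cite{OQV} showed that it is a weak limit of invariant measures for KdV, mKdV and the cubic Schr\"odinger equation on $\T$. They proposed this formal invariance as a way to approach other equations, and their argument stopped at quartic Hamiltonians. Flows preserving white noise were later constructed for the fourth order cubic equation \cite{OTW}. Very recently Deya \cite{D} constructed one for the defocusing cubic equation on $\T$, using its integrability. This is the case $n_r=1$ that we exclude.

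In the probabilistic scaling of Deng, Nahmod and Yue \cite{DNY}, white noise is critical for $n_r=1$ and supercritical for $n_r\ge2$. This scaling is a prediction based on the first Picard iterate. It does not exclude that a renormalization produces a nonlinear limit, and on the ball there are strong solutions beyond it \cite{BCST}. Theorem \ref{thm1} shows that for white noise on tori the threshold is real. For \eqref{NLS}, formal invariance never turns into an interacting flow.

The closest predecessor of Theorem \ref{thm2} is due to Lukkarinen and Spohn \cite{LS}. They derived the kinetic decay of the equilibrium covariance for the cubic lattice equation, in dimensions $d\ge4$ and for short kinetic times. Deng and Hani \cite{DH1,DH2} derived the wave kinetic equation out of equilibrium for the cubic equation in $d\ge3$. For one dimensional models see \cite{V,dS,Z}, and \cite{BB} for a study of the kinetic regime of the quintic equation. The logarithmic count of exact resonances appears in \cite{FGH}. The dominance of the ``melonic'' diagrams summed by \eqref{DIA} was shown in \cite{DELRV} for resonant systems with random coefficients. Here the equation has no disorder, and neither the time nor the rate at which the coupling vanishes is restricted.

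\subsection{Outline of the proof}
We do not estimate a Picard expansion of the solution. Since $\mu$ is invariant, the generator $H$ of the flow is self-adjoint on $L^2(\mu)$. We show that the interactions with large modulation can be removed from $H$, at the price of a frequency shift (Proposition \ref{prop}). The argument is modelled on the controlled functions of Gubinelli and Perkowski \cite{GP} and on the a priori estimates for rough drivers of Bailleul and Gubinelli \cite{BG}. Once the modulations are bounded, different trees of interactions live on mutually singular sets of frequencies. The dynamics then reduces to a solvable model on trees.

The paper is organized as follows. Section 2 contains the Wick form of the generator and the lattice point estimates. Section 3 studies the tree model. In Section 4 we prove both theorems, assuming Proposition \ref{prop}, which is proved in Section 5. Section 6 contains some remarks.

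\section{Wick ordering and resonances}

We assume \eqref{weak} unless stated otherwise, and put $\beta_r=\lambda_rT$ and $R=\max\cI$. Implicit constants depend on $d$, $\cI$, $\rho$ and on fixed auxiliary functions, but not on $N$.

\subsection{The generator}
We only keep the modes $k\in[-N,N]^d$. A \emph{particle} is a pair $a=(k,\sigma)$ with $\sigma=\pm1$. It has charge $\sigma$, momentum $\sigma k$ and energy $\mathcal E(a)=T\sigma|k|^2$. We write $\bar a=(k,-\sigma)$, $z_{(k,+)}=u_k$, $z_{(k,-)}=\overline{u_k}$ and $A_a=\partial/\partial z_a$. Then $L^2(\mu)$ is the symmetric Fock space over the particles. Multiplication by $z_a$ is $A_a^*+A_{\bar a}$, and $A^*_{a_1}\cdots A^*_{a_m}1=\,:\!z_{a_1}\cdots z_{a_m}\!:$. Let $\Pi_n$ project onto the chaoses of degree at most $n$, and let $\cN$ be one plus the degree. Inner products are linear in the second slot.

For tuples $\ba,\bb$ of particles, let $Q(\ba)$ be the total charge. Call $\omega(\ba,\bb)=\mathcal E(\bb)-\mathcal E(\ba)$ the \emph{modulation}. If $\ba$ and $\bb$ have the same total charge and momentum, let $w(\ba,\bb)$ be the product of $\rho(k/N)$ over both tuples. Otherwise let $w(\ba,\bb)=0$.

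Fix $E_0\in\R$ and define the self-adjoint operator $H$ by
\[
(e^{-itH}F)(u(0))=e^{itE_0}F(u(Tt)).
\]
Polynomials belong to its domain. Apply the chain rule, expand the Wick products in $A^*$ and $A$, and symmetrize in the annihilated particles. This gives, on polynomials,
\begin{gather}
H=D+\sum_{r\in\cI}\sum_{m=1}^{2r-1}B_{r,m},\qquad D=\sum_a\mathcal E(a)A_a^*A_a-E_0,\notag\\
B_{r,m}=\frac{c_r\beta_r}{m!\,(2r-m)!}\sum_{|\ba|=m,\ |\bb|=2r-m}Q(\ba)\,w(\ba,\bb)\,A_\bb^*A_\ba .\label{B}
\end{gather}
The factor $Q(\ba)$ is important: neutral tuples do not interact. We split the interaction as $B^++B^0+B^-$, where $B^+=\sum_rB_{r,1}$ and $B^-=\sum_rB_{r,2r-1}$. For a real function $f$, let $B^+[f]$ be $B^+$ with the factor $f(\omega)$ inserted, and let $B^-[f]$ be its adjoint.

Let $\sum_\bk$ denote the sum over $k_1-k_2+\dots+k_{2r-1}=k$. Define
\[
\Sigma[f]=\sum_as_a[f]A_a^*A_a,\qquad
s_{(k,\sigma)}[f]=\sum_rc_r\beta_r^2\sum_\bk\varrho(\bk/N)\,f\big(\sigma T\Omega(\bk)\big).
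\]
Fix a smooth even $\chi:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $\La\ge2$, put $\chi_\La=\chi(\cdot/\La)$ and $y(\omega)=(1-\chi_\La(\omega))/\omega$. The truncated generator, acting on polynomials, is
\begin{equation}\label{HL}
H_\La=D+B^+[\chi_\La]+B^-[\chi_\La]-\Sigma[(1+\chi_\La)y].
\end{equation}

\subsection{Lattice point estimates}
We have
\[
|k_1|^2-|k_2|^2+|k_3|^2-|k_1-k_2+k_3|^2=2(k_2-k_1)\cdot(k_3-k_2).
\]
Iterating this identity gives linear coordinates on $\{\eta_1-\dots+\eta_{2r-1}=\xi\}$ in which
\begin{equation}\label{coord}
\Omega=2x\cdot x',\qquad d_\xi\eta=dx\,dx',\qquad x,x'\in\R^{n_r}.
\end{equation}
For integer $\xi$ they map the integer points onto $\Z^{2n_r}$. With large fixed constants $A_0,C_0$, put
\[
W(t)=\frac1N\sum_{j\in\Z,\ |j|\le C_0N}\ \sum_{m\in\Z}\jb{N(tj-\pi m)}^{-A_0}\lesssim1 .
\]

\begin{lemma}\label{lemW}
For $t_0>0$, the integral $\int_0^{t_0}W^n\,dt$ is $O(N^{-2}(1+t_0\log N))$ if $n=2$, and $O(N^{-2}(1+t_0))$ if $3\le n\le n_R$.
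\end{lemma}

\begin{proof}
We have $W^n\le N^{-n}\sum\jb{N(tj-\pi m)}^{-A_0}$, summed over $j,m\in\Z^n$ with $|j|\lesssim N$. We divide the terms into three classes.

\smallskip\noindent$\bullet$ (a) $m=0$, $j\ne0$. These contribute $\lesssim N^{-n}\sum_j(N|j|)^{-1}\lesssim N^{-2}$.

\smallskip\noindent$\bullet$ (b) $j=0$, or $j\wedge m\ne0$. We claim that these contribute $O(N^{-n}t_0)$. This is clear for $j=0$. The sum of the other terms is $\pi$-periodic, so we may take $t_0\le\pi$. Let $M=CNt_0$ with $C$ large. If $|m|>M$, then $|tj-\pi m|\ge|m|$ on $[0,t_0]$, and these terms are negligible.

If $j\wedge m=b\ne0$, then $|tj-\pi m|\ge\pi|b|/|j|$ for all $t$. The integral of the term is therefore $O(N^{-n-2}|b|^{1-A_0})$. Given $b$, the vector $m$ lies in a fixed plane. Given $m$ as well, $j$ lies on a line whose lattice points have spacing $|m|/\gcd(m)\ge|m|/|b|$. So the number of pairs with $0<|m|\le M$ is $O(M^2+N|b|M)=O(|b|N^2t_0)$. Summing over $b$ proves the claim.

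\smallskip\noindent$\bullet$ (c) $j=gj'$ and $m=ej'$, with $j'$ primitive, $g\ge1$ and $e\ne0$. The term is a bump of width $(N|j|)^{-1}$ at $t=\pi e/g$. The sum over $e$ contributes $O(N^{-n}t_0\,g/(N|j|))$. For $t_0<1/g$ this uses $|t-\pi e/g|\gtrsim|e|/g$. Hence all terms with a given $g$ contribute $O(N^{-2}t_0g^{1-n})$. It remains to sum over $g\lesssim N$.
\end{proof}

\begin{lemma}\label{lemS}
Let $k/N\to\xi$, let $F$ be smooth, and put
\[
S(t)=c_r\beta_r^2\sum_\bk(\varrho F)(\bk/N)\,e^{-itT\Omega(\bk)} .
\]
Then $\int_0^{t_1}|S|\lesssim1+t_1$, uniformly in $k$ and $N$. For continuous, rapidly decreasing $h$ on $[0,\infty)$,
\[
\int_0^\infty hS\,dt\to c_r\theta_rh(0)\int_0^\infty\!\!\int e^{-is\Omega}\varrho F\,d_\xi\eta\,ds+\p_{r,\xi}(F)\int h\,d\fm_r .
\]
\end{lemma}

\begin{proof}
Drop the index $r$, and write $c\varrho F$ as $G(x,x')$ in the coordinates \eqref{coord}. It depends on $k/N$ and converges in $C_c^\infty$. Poisson summation in $x'$ gives
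\[
S(t)=\gamma T^2N^{2-n}\sum_{j,m\in\Z^n}\hat G\big(j/N,\,2N(Ttj-\pi m)\big),
\]
where the Fourier transform is in the second variable. So $|S(t)|\lesssim\gamma T^2N^2W(Tt)^n$. The first claim follows from Lemma \ref{lemW} and \eqref{T}. We may now assume that $h$ has compact support, and use the three classes above.

Class (b) contributes $O(\gamma T^2N^{2-n})$, which tends to zero. In classes (a) and (c), the terms with $|j|\le\eps N$ contribute $O(\eps)$, so we may disregard them. In class (a), substitute $s=N^2Tt$. This gives a Riemann sum converging to $\theta h(0)\iint_0^\infty\hat G(x,2sx)\,ds\,dx$, which is the first term of the limit.

In class (c), the bump at $t=\pi e/(gT)$ has width $O(1/(\eps N^2T))\to0$. Its integral is
\[
2\pi\gamma TN^{-n}\int G(j/N,x')\,\delta(2x'\cdot j/N)\,dx' .
\]
The vectors with $\gcd(j)=g$ have density $1/(\zeta(n)g^n)$, uniformly for $g\le N^{1-\eps}$. They contribute $O(\gamma T^2g^{1-n})$, and asymptotically
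\[
\frac{2\pi\gamma T}{\zeta(n)g^n}\,\p_{r,\xi}(F)\sum_{e\ge1}h\Big(\frac{\pi e}{gT}\Big).
\]
If $n\ge3$, dominated convergence in $g$ gives $\p_{r,\xi}(F)\int h\,d\fm_r$ in each of the three cases for $T_*$. If $n=2$ and $\vartheta=0$, the total tends to zero. If $n=2$ and $\vartheta>0$, then $T\gtrsim1/\log N$. The values $g\notin[N^\eps,N^{1-\eps}]$ contribute $O(\eps)$. For the others $gT\to\infty$, so the sum over $e$ is $gT(\pi^{-1}\int h+o(1))$. Summing over $g$ and letting $\eps\to0$ gives $\frac{2}{\zeta(2)}\vartheta\,\p_{r,\xi}(F)\int h$.
\end{proof}

We record two consequences. First, Fourier inversion gives the vague convergence
\begin{equation}\label{equi}
c_r\beta_r^2\sum_\bk\varrho(\bk/N)\,\delta_{(T\Omega(\bk),\,\bk/N)}\to\nu_r\otimes\p_{r,\xi}.
\end{equation}
Here $\nu_r$ is the even tempered measure with $\int e^{-i\omega t}\nu_r(d\omega)=2\pi\theta_r\delta_0+\fm_r+\check\fm_r$, and $\check\fm_r$ is the reflection of $\fm_r$. It is nonnegative by \eqref{equi} with $\xi=0$.

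Second, for $i=1,2$ we have $(1-\chi_\La^i(\omega))/\omega=\int h(\La t)e^{-i\omega t}dt$. The function $h$ is bounded, odd, purely imaginary, rapidly decreasing, and continuous except at $0$, where $h(0+)=\sqrt{-1}/2$. Therefore
\begin{equation}\label{shift}
|s_a[y]|+|s_a[\chi_\La y]|\lesssim1,\qquad s_{(k,\sigma)}[(1+\chi_\La)y]+\sigma\Im\Gamma(k/N)\to0 .
\end{equation}
The bound is uniform in $\La$, and the limit is for fixed $\La$. The limits in \eqref{equi} and \eqref{shift} hold along every convergent sequence $k/N$, so they are uniform in $k$.

For $L\ge1$, consider the $m$-tuples of particles with given \emph{nonzero} total charge, given total momentum, and total energy in a given interval of length $L$. Let $\fn_m(L)$ be the largest possible number of them. Note that $\fn_1=1$.

\begin{lemma}\label{lemN}
There is $\delta_N\to0$ such that for $r\in\cI$, $2\le m\le2r-2$ and $L,L'\ge1$,
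\[
\beta_r^2\,\fn_{2r-1}(L)\lesssim L,\qquad \beta_r^2\,\fn_m(L)\,\fn_{2r-m}(L')\lesssim\delta_N^2(LL')^{2/3}.
\]
\end{lemma}

\begin{proof}
Fix the charges of $m\geq2$ particles, with sum $Q\ne0$, and their total momentum. The energy divided by $T$ is a quadratic polynomial $q$ in $p=d(m-1)$ integer variables. Its matrix is integral, with determinant $\pm Q^d\ne0$. Let $\Xi(t)$ be the sum of $e^{itq}$ with a smooth cutoff at scale $N$. Squaring $\Xi$ and applying Poisson summation to the resulting linear phase gives $|\Xi(t)|^2\lesssim N^{2p}W(t)^p$. Majorize the interval by a nonnegative function with Fourier support in $[-1/L,1/L]$. Then
\begin{equation}\label{weyl}
N^{-p}\fn_m(L)\lesssim L\int_0^{1/L}W(Tt)^{p/2}dt .
\end{equation}
For $m=2r-1$ we have $p=2n_r$, and Lemma \ref{lemW} gives the first bound.

Let $N_*=\min(N^2T,N^2)$, so that $N_*\to\infty$. By \eqref{T}, $\beta_r^2N^{2n_r}\le\min(N_*,N^2/\ell_r)$. Since $Q\ne0$, two of the particles have the same charge. Varying one coordinate of their relative momentum gives
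\[
N^{-p}\fn_m(L)\lesssim N^{-1}\big(1+\sqrt{L/T}\big)\lesssim(L/N_*)^{1/2}.
\]
If $p\ge3$, then \eqref{weyl}, H\"older's inequality and Lemma \ref{lemW} give
\[
N^{-p}\fn_m(L)\lesssim\Big(L\int_0^1W(Tt)^2dt\Big)^{2/3}\lesssim L^{2/3}N_*^{-3/5}.
\]
The values of $p$ for $m$ and $2r-m$ add up to $2n_r$. So the second bound follows, unless both values equal $2$. In that case $n_r=2$, and the quadratic part of $q$ is definite or is a multiple of $x_1x_2$ in suitable integer coordinates. Counting the points of an elliptic annulus, or summing $\min(N,1+L/(T|x_1|))$ over $x_1$, gives $\fn_m(L)\lesssim N+(NL/T)^{2/3}$. Hence $|\beta_r|\fn_m(L)\lesssim(\log N)^{-1/2}+N_*^{-1/6}L^{2/3}$, and likewise for $2r-m$.
\end{proof}

\section{The tree model}

In this section $\La$ is fixed. We also fix $a=(k,\sigma)$ with $k/N\to\xi$, and take $E_0=\mathcal E(a)$.

\subsection{Tree vectors}
A \emph{tree} is either a leaf, or a vertex $v$ of some order $r_v\in\cI$ with an ordered list of $2r_v-1$ trees as its children. The root has charge $\sigma$. The children of a vertex of charge $\sigma_v$ have charges $\sigma_v,-\sigma_v,\dots,\sigma_v$. A \emph{decoration} gives a frequency to each vertex and leaf, so that the frequency $\eta_v$ of a vertex is the alternating sum of those of its children. It is determined by the frequencies of the leaves. Let $\Omega_v$ be $\sigma_v$ times $\Omega$ of the children of $v$.

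A \emph{clade} is the set of all leaves below a vertex. For a set $S$ of leaves with total charge $Q=\pm1$, put
\[
\Omega_S=\sum_{i\in S}\sigma_i|\eta_i|^2-Q\Big|\sum_{i\in S}\sigma_i\eta_i\Big|^2 .
\]
For a clade, $\Omega_S$ is the sum of the $\Omega_v$ over the corresponding subtree.

Give each vertex an additional variable $\omega_v\in\R$. For a tree $\tau$ with root frequency $\xi$, define from the root downwards
\[
\m_\tau=\prod_v\nu_{r_v}(d\omega_v)\,\p_{r_v,\eta_v}.
\]
Its discrete version $\m_\tau^N$ has an atom for each integer decoration $\bk$ with root frequency $k$. The atom is at $\eta=\bk/N$, $\omega_v=T\Omega_v(\bk)$, and has mass $\prod_vc_{r_v}\beta_{r_v}^2w_v^2$. Here $w_v$ is the weight $w$ between $v$ and its children. Iterating \eqref{equi} shows that $\m^N_\tau\to\m_\tau$ vaguely.

\begin{lemma}\label{lemnull}
Let $S$ be a set of leaves of $\tau$.

\noindent{\rm(i)} If $|S|\ge3$, $S$ has charge $\pm1$ and $S$ is not a clade, then $\m_\tau(\Omega_S=0)=0$.

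\noindent{\rm(ii)} If $S$ is nonempty and proper, then $\m_\tau(\sum_S\sigma_i\eta_i=P)=0$ for every $P\in\R^d$.
\end{lemma}

\begin{proof}
Use the coordinates $(x_v,x_v')$ of \eqref{coord} at each vertex. The frequency marginal of $\m_\tau$ is absolutely continuous with respect to $\prod_v\delta(x_v\cdot x_v')$. Since $n_r\ge2$, the part $x_v\ne0$ of the cone $\{x_v\cdot x_v'=0\}$ is a connected analytic manifold, dense in the cone. So a polynomial which vanishes on a set of positive measure vanishes on the whole product of the cones. Each cone spans its ambient space, which proves (ii).

Suppose that (i) fails. The form $\Omega_S$ is invariant under a common translation of all frequencies. It is therefore a quadratic form in the $(x_v,x_v')$, independent of $\xi$. Its restriction to the variables of $v$ vanishes on the cone, and so is a multiple of $\Omega_v$. Its cross terms vanish because the cones span. Hence $\Omega_S=\sum_vb_v\Omega_v$ for some constants $b_v$. This is an identity of quadratic forms in the free variables $P_i=\sigma_i\eta_i$.

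For $i\ne j$, the coefficient of $P_i\cdot P_j$ on the right depends only on the last common ancestor of $i$ and $j$. On the left it is nonzero exactly when $i,j\in S$. Let $v$ be the last common ancestor of $S$. Some pair in $S$ has last common ancestor $v$, so every such pair of leaves lies in $S$. Thus $S$ is the clade of $v$, a contradiction.
\end{proof}

Write $\alpha=(\xi,\sigma)$. Let $\cT_\alpha$ be the subspace of $\bigoplus_\tau L^2(\m_\tau)$ consisting of the functions supported where all $|\omega_v|\le2\La$. Let $\e$ be the unit vector of the tree with one leaf. We define $\Pi_n$ and $\cN$ on $\cT_\alpha$ using the number of leaves as the degree.

Let $\hat B$ be the sum, over all leaves $i$ and all $r\in\cI$, of the operation which turns $i$ into a vertex $v$ of order $r$ and multiplies by $\sigma_v\chi_\La(\omega_v)$. Its adjoint integrates out a \emph{terminal} vertex, i.e.\ one whose children are all leaves. Set
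\[
\hat H=\sum_v\omega_v+\sum_{\text{leaves }i}\sigma_i\Im\Gamma(\eta_i)+\hat B+\hat B^* .
\]
A \emph{test vector} is a finite family $F=(F_\tau)$ of functions which are continuous in all variables, including the root frequency, and vanish unless all $|\omega_v|\le2\La$. The operator $\hat H$ preserves test vectors. We define a polynomial by summing over the atoms of the $\m_\tau^N$:
\[
J_NF=\sum_\tau\sum_\bk F_\tau\,\prod_v\beta_{r_v}w_v\ :\!\prod_{\text{leaves }i}z_{(k_i,\sigma_i)}\!:\ .
\]
In particular $J_N\e=z_a$.

\begin{lemma}\label{lemJ}
Let $F$ be a test vector. As $N\to\infty$:

\noindent{\rm(i)} $\limsup\|J_NF\|\le\|F\|$;

\noindent{\rm(ii)} $\|H_\La J_NF-J_N\hat HF\|\to0$;

\noindent{\rm(iii)} any finite family of variables $J_NF$, with possibly different roots, is tight, and all its limit points in law are Gaussian.
\end{lemma}

\begin{proof}
Let $f_\tau=F_\tau\prod_v\beta_{r_v}w_v$, regarded as a function of the leaf frequencies. Then $\|f_\tau\|_{\ell^2}^2\prod_vc_{r_v}=\int|F_\tau|^2d\m_\tau^N$ is bounded. Call a configuration \emph{$S$-resonant} if $|T\Omega_S(\bk)|\le C\La$, where $C$ is a large constant depending on $F$. If $S$ is a clade, then $f_\tau$ is supported on such configurations. On the other hand, they satisfy $|\Omega_S(\bk/N)|\le C\La/(N^2T)\to0$. So Lemma \ref{lemnull} and vague convergence show:
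\begin{equation}\label{sing}
\text{if $S$ is not a clade, the $S$-resonant part of $f_\tau$ tends to $0$ in $\ell^2$.}
\end{equation}

(i) By Wick's theorem, $\|J_NF\|^2$ is a sum of terms $\jb{f_\tau,f_{\tau'}}$, one for each charge preserving bijection between the leaves of $\tau$ and $\tau'$. If a clade of one tree does not correspond to a clade of the other, the term tends to zero by \eqref{sing}. Given $\tau$, the remaining terms correspond to the $\prod_vc_{r_v}$ charge preserving reorderings of the children. Bound each of them by $\frac12(\|f_\tau\|^2+\|f_{\tau'}\|^2)$.

(ii) The operators $D$ and $B^+[\chi_\La]$ correspond exactly to $\sum_v\omega_v$ and $\hat B$. The last term of \eqref{HL} is handled by \eqref{shift}. The operator $B^-[\chi_\La]$ is a sum over sets $S$ of $2r-1$ leaves with charge $Q=\pm1$. It replaces $S$ by a single leaf, with the factor $c_r\beta_rQ\,w\,\chi_\La(T\Omega_S)$. For a given $S$, this merging is bounded on $\ell^2$ by the Cauchy--Schwarz inequality and Lemma \ref{lemN}. There are three cases.

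If $S$ is the clade of a terminal vertex, then \eqref{equi} gives the corresponding term of $J_N\hat B^*F$, up to $o(1)$. If $S$ is not a clade, the merging only sees the $S$-resonant part of $f_\tau$, and \eqref{sing} applies. Finally, let $S$ be the clade of a nonterminal vertex. It contains a smaller clade $S'$, so we may restrict the merging to $S'$-resonant configurations. But $S'$ is not a clade of the tree with a single vertex and leaves $S$. By \eqref{sing} for this tree, which is uniform in the root frequency by compactness, the restricted merging has norm $o(1)$.

(iii) Regard $f_\tau$ as a matrix, with rows indexed by the frequencies in a nonempty proper set $S$ of leaves and columns indexed by the others. By conservation of momentum, it is block diagonal with respect to $\sum_S\sigma_ik_i$. By Lemma \ref{lemnull}(ii), the largest Hilbert--Schmidt norm of a block tends to zero. Hence so does the operator norm. It follows that all nontrivial contractions between the kernels $f_\tau$ and their conjugates tend to zero in $\ell^2$.

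We now use the theorem of Nualart--Peccati and Peccati--Tudor \cite{NP,PT}. It says that a vector of multiple Wiener integrals of fixed orders converges to a Gaussian vector if its covariances converge and the nontrivial self-contractions of its kernels tend to zero. Apply it along subsequences to the real and imaginary parts of the chaos components.
\end{proof}

\subsection{Solution of the tree model}
On trees with $n$ leaves, $\hat H$ has norm at most $C_\La n$, and it adds at most $2R$ leaves. So finite vectors are analytic, and $\hat H$ is essentially self-adjoint on them. Put
\[
\Psi_\alpha(t)=e^{-it\hat H}\e,\qquad C^\La_\alpha(t)=\jb{\e,\Psi_\alpha(t)} .
\]
Reversing all charges and all $\omega_v$ shows that $C^\La_{(\xi,-)}=\overline{C^\La_{(\xi,+)}}$. We write $C_\xi^\La=C^\La_{(\xi,+)}$.

\begin{lemma}\label{lemT}
{\rm(i)} For each $p\ge0$ there is $b_p$ such that $\|\cN^p\Psi_\alpha(t)\|\le b_pe^{b_pt}$ for all $t\ge0$, $\alpha$ and $\La$.

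\noindent{\rm(ii)} For $\Im z>0$ and every $n$, $\Pi_n(\hat H-z)^{-1}\e$ is a test vector.

\noindent{\rm(iii)} As $\La\to\infty$, $C_\xi^\La(t)$ converges to the unique bounded continuous solution of \eqref{DIA}, uniformly in $\xi$ and locally uniformly in $t$.
\end{lemma}

\begin{proof}
The complement of $\e$ is a direct integral of the spaces $\bigotimes_i\cT_{\alpha_i}$ over the data $(r,\omega,\eta)$ of the root vertex, where $\alpha_i$ are its children. The compression of $\hat H$ to this complement is $\omega+\sum_i\hat H_{\alpha_i}$, and its coupling to $\e$ is bounded. By Duhamel's formula, the component of $\Psi_\alpha(t)$ over $(r,\omega,\eta)$ is
\begin{equation}\label{rec}
-i\sigma\chi_\La(\omega)\int_0^tC^\La_\alpha(t-s)\,e^{-i\omega s}\bigotimes_i\Psi_{\alpha_i}(s)\,ds .
\end{equation}
Let $\hat\nu_r^\La(s)=\int\chi_\La^2e^{-i\omega s}d\nu_r$. It follows that
\begin{equation}\label{DIAL}
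\partial_tC^\La_\xi(t)=-i\Im\Gamma(\xi)\,C_\xi^\La(t)-\sum_r\int_0^t\hat\nu^\La_r(s)\,\cK_r[C^\La]_\xi(s)\,C_\xi^\La(t-s)\,ds .
\end{equation}
The function $\hat\nu_r^\La$ is the convolution of $2\pi\theta_r\delta_0+\fm_r+\check\fm_r$ with an even Schwartz approximate identity of width $1/\La$. In particular $\int_0^t|\hat\nu_r^\La|\lesssim1+t$, uniformly in $\La$.

(i) For $b\ge1$, let $G=\sup_{\alpha,t}e^{-bt}\|\min(\cN,n)^p\Psi_\alpha(t)\|$, which is finite. The weight $\min(\cN,n)^p$ of a tree is at most a constant times the sum of the weights of the children of its root. Square \eqref{rec} and integrate in $\omega$ first. Using $\|\Psi\|=1$ and $|C^\La|\le1$, we get
\[
\|\min(\cN,n)^p\Psi_\alpha(t)\|^2\le4^p+C_pG^2\sum_r\int_0^t\!\!\int_0^t|\hat\nu_r^\La(s-s')|e^{b(s+s')}ds\,ds'\le4^p+C_p'G^2\frac{e^{2bt}}b .
\]
Take $b\ge2C_p'$ and let $n\to\infty$.

(ii) The moments $\jb{\e,\hat H^m\e}$ are continuous in $\xi$ and determine the spectral measure. So $C_\xi^\La(t)$ is jointly continuous. By \eqref{rec} and induction, each component of $\Psi_\alpha(t)$ is continuous and grows at most polynomially in $t$. Now use $(\hat H-z)^{-1}\e=i\int_0^\infty e^{izt}\Psi_\alpha(t)\,dt$.

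(iii) By \eqref{DIAL}, $|\partial_tC^\La|\lesssim1+t$. When \eqref{DIAL} is integrated in time, $\hat\nu_r^\La$ is tested against
\[
G_r(s)=\cK_r[C^\La]_\xi(s)\int_0^{(t-s)_+}C_\xi^\La .
\]
This function is Lipschitz on $[0,\infty)$, uniformly in $\La$. Therefore
\[
\int_0^\infty\hat\nu_r^\La G_r\,ds=\pi\theta_rG_r(0)+\int G_r\,d\fm_r+O(1/\La),
\]
locally uniformly in $t$. Since $\cK_r[C^\La]_\xi(0)=\p_{r,\xi}(1)$, the function $C^\La$ solves the integrated form of \eqref{DIA} up to $O(1/\La)$. Gronwall's inequality gives both convergence and uniqueness.
\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}

The link between $H$ and $H_\La$ is the following estimate, which is proved in Section 5.

\begin{proposition}\label{prop}
There is $p$, depending only on $d$ and $\cI$, with the following property. Let $\Im z>0$. For all $N$, $E_0$, $\La\ge2$ and all polynomials $\phi$,
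\[
\|(H-z)^{-1}(H-H_\La)\phi\|\le C_z\big(\La^{-1/40}+\delta_N\La^{1/10}\big)\big(\|\cN^p\phi\|+\|\cN^p(H_\La-z)\phi\|\big).
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm2}]
Modes outside $[-N,N]^d$ evolve linearly and are independent of the others. So let $a=(k,+)$ with $k\in[-N,N]^d$ and $k/N\to\xi$, and take $E_0=\mathcal E(a)$. Then $X_k(t)=e^{-itH}z_a$.

Let $p$ be as in Proposition \ref{prop}. Fix $z$ with $\Im z>b_{p+2}+1$, and let $\hat\phi=(\hat H-z)^{-1}\e$. By Lemma \ref{lemT}(i), $\|\cN^{p+2}\hat\phi\|$ is bounded uniformly in $\La$. The vector $(\hat H-z)\Pi_n\hat\phi-\e=[\hat H,\Pi_n]\hat\phi$ only involves degrees within $2R$ of $n$. So for each $\La$ we can choose $n$ such that the test vector $F=\Pi_n\hat\phi$ satisfies
\[
\|\cN^p((\hat H-z)F-\e)\|\le1/\La .
\]
We write
\[
(H-z)^{-1}z_a-J_NF=(H-z)^{-1}\big[z_a-(H_\La-z)J_NF\big]-(H-z)^{-1}(H-H_\La)J_NF .
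\]
Since $J_N$ commutes with $\cN$, Lemma \ref{lemJ} and Proposition \ref{prop} give
\begin{equation}\label{approx}
\limsup_{N\to\infty}\|(H-z)^{-1}z_a-J_NF\|\le C_z\La^{-1/40}.
\end{equation}
Now $\jb{z_a,J_NF}\to i\int_0^\infty e^{izt}C_\xi^\La(t)\,dt$. Letting $\La\to\infty$, we obtain
\[
\jb{z_a,(H-z)^{-1}z_a}\to i\int_0^\infty e^{izt}C_\xi(t)\,dt
\]
for all $z$ with large imaginary part. By Lemma \ref{lemT}(iii), $C_\xi$ is the characteristic function of a probability measure. So the spectral measures of $z_a$ converge weakly to it, and the covariances converge locally uniformly.

For $t>0$, $e^{-itx}$ is the bounded, locally uniform limit of $(1+itx/m)^{-m}$ as $m\to\infty$. The latter is a uniform limit on $\R$ of linear combinations of functions $(x-z)^{-1}$ with $z$ near $im/t$. The spectral measures are tight. Hence \eqref{approx} shows that for every $\eps>0$ and all large $N$, $X_k(t)$ is within $\eps$ in $L^2$ of $J_NF$, for some $\La$ and some test vector $F$. The same $\La$ can be used for finitely many times and modes. By Lemma \ref{lemJ}(iii) and stationarity, all limit points of the finite dimensional distributions are Gaussian.

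Finally, the flow commutes with translations and phase rotations. So $\E[X_k(t)X_l(s)]=0$ for all $k,l$, and $\E[X_k(t)\overline{X_l(s)}]=0$ for $k\ne l$. The variables have uniformly bounded moments, so the covariances pass to the limit and identify it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
We first note that under \eqref{weak},
\begin{equation}\label{nondeg}
|C_0(t)|<1\quad\text{for all small }t>0 .
\end{equation}
Indeed, $\p_{r,0}(1)>0$ and $\sum_r(\theta_r+\vartheta_r)=1$. If some $\theta_r>0$, then $|C_0|^2$ has right derivative $-2\Re\Gamma(0)<0$ at $t=0$. Otherwise $C$ is real and each $\fm_r$ is a multiple of Lebesgue measure, not all of them zero. Then $C_0'(0)=0$ and $C_0''(0)<0$.

By \eqref{T}, $\kappa_N^2T^2\le1\le\kappa_N^2(T+T^2)$. So the three cases correspond to $T\to\infty$, $T\sim1$ and $T\to0$. Invariance of $\mu$ makes the high frequency tails uniformly small in $L^2(\mu;H^s)$. It therefore suffices to consider finitely many fixed modes, for which $\xi=0$. We pass to subsequences freely.

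\smallskip\noindent$\bullet$ {\bf(i)} The coupling is weak and $t/T\to0$. Local uniform convergence of the covariance gives $\E|X_k(t/T)-X_k(0)|^2\to0$.

\smallskip\noindent$\bullet$ {\bf(ii)} The coupling is weak and $T\to T_*\in(0,\infty)$. By Theorem \ref{thm2}, the processes $e^{i|k|^2t}u_k(t)$ converge to independent Gaussian processes with covariance $C_0(t/T_*)$. In the limit, the conditional variance of $u_0(t)$ given $u(0)$ is $1-|C_0(|t|/T_*)|^2$. By \eqref{nondeg} this is positive for small $t\ne0$. A limit in probability would be a function of $u(0)$, so there is none.

\smallskip\noindent$\bullet$ {\bf(iii)} Let $f=|u_0|^2-1$, which has norm $1$, and put $c_N(t)=\E[f(u(t))f(u(0))]$. This is a characteristic function. Suppose that $|u_0(t)|$ has a stochastically continuous limit. By uniform integrability, $c_N$ converges pointwise to a function which is continuous at $0$. By L\'evy's theorem the convergence is locally uniform. Hence
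\begin{equation}\label{contra}
c_N(t_N)\to1\quad\text{whenever }t_N\to0 .
\end{equation}
If $N^2T\to\infty$, then Theorem \ref{thm2} gives $c_N(tT)\to|C_0(t)|^2$. Since $T\to0$, this contradicts \eqref{nondeg} and \eqref{contra}.

It remains to treat the case where $N^2T$ is bounded. Then \eqref{T} gives $\sum_r\gamma_r\gtrsim N^2$, so that
\[
v:=\Big(\sum_r\lambda_r^2N^{2n_r}\Big)^{1/2}\gtrsim N^2 .
\]
Let $\mathsf H=H/T$ with $E_0=0$. By \eqref{B}, $\mathsf Hf=T^{-1}B^+f$, which is orthogonal to $f$. Its component of degree $2r$ is $\lambda_r(G-\overline G)$, where $G=\sum_\bk w:\!\overline{u_0}\,u_{k_1}\overline{u_{k_2}}\cdots u_{k_{2r-1}}\!:$. The monomials with all $k_i\ne0$ do not cancel, so $\|\mathsf Hf\|\sim v$. Schur's test, using only conservation of momentum, bounds $\mathsf H$ by $C(N^2+v)$ on polynomials of bounded degree. So $\|\mathsf H^2f\|\lesssim v^2$, and
\[
c_N(t/v)=1-\frac{t^2}{2}\,\frac{\|\mathsf Hf\|^2}{v^2}+O(|t|^3).
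\]
For a small fixed $t>0$, this contradicts \eqref{contra}.
\end{proof}

\section{Removal of large modulations}

We now prove Proposition \ref{prop}. Let $X^s$ carry the norm $\|\phi\|_s=\|\jb D^s\phi\|$. For dyadic $L\ge1$, let $P_L$ be the spectral projection onto $L\le\jb D<2L$. We say that an operator $O$ has \emph{size} $\eps$ from $X^s$ to $X^{s'}$ if
\[
\|O\Pi_n\phi\|_{s'}\lesssim\eps\,n^c\|\phi\|_s\quad\text{for all }n\ge1 .
\]
When no spaces are named, $s=s'=0$. The exponent $c$ depends only on $d$ and $\cI$, and may change from line to line. Constants are independent of $N$, $E_0$ and $\La$. All our operators change the degree by at most $2R$.

\subsection{First and second order estimates}
On symmetric tensors of degree $n$, an operator $\sum K(\ba,\bb)A_\bb^*A_\ba$ equals $O(n^c)$ times the symmetrization of $K\otimes\mathrm{Id}$. Fix the particles on which it does not act. Then projections $P_L$ on the right and $P_{L'}$ on the left confine $\mathcal E(\ba)$ and $\mathcal E(\bb)$ to intervals of length $O(L)$ and $O(L')$. We bound such operators by Schur's test.

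Since $Q(\ba)\ne0$ in \eqref{B}, Lemma \ref{lemN} shows that $P_{L'}B^0P_L$ has size $\delta_N(LL')^{1/3}$. Hence
\begin{equation}\label{B0}
B^0:X^{3/8}\to X^{-3/8}\quad\text{has size }\delta_N .
\end{equation}
Likewise, if $|f|\le1$, then $P_LB^+[f]$ has size $L^{1/2}$. If in addition $f$ is supported in $|\omega|\lesssim M$, then $B^+[f]$ has size $M^{1/2}$. Summing over $L$, we find that
\begin{equation}\label{B+}
B^+[\chi_\La]:X^0\to X^{-s}\quad\text{has size}\quad
\begin{cases}\La^{1/2-s},&0\le s<1/2,\\ (\log\La)^{1/2},&s=1/2,\\1,&s>1/2.\end{cases}
\end{equation}

Let $Y=B^+[y]$, so that $[D,Y]=B^+[1-\chi_\La]$. Decompose $y=\sum_My_M$, where $M=2^j\La$ with $j\ge0$, and $y_M=(\chi_{2M}-\chi_M)/\omega$. Put $Y_M=B^+[y_M]$. Then $Y_M$ has size $M^{-1/2}$, $P_LY_M$ has size $L^{1/2}/M$, and $Y_M$ changes $D$ by $O(M)$. Consider separately the inputs with $\jb D\lesssim M$ and those with $\jb D\gg M$. On $X^s$ with $0\le s<1$ and $s\ne1/2$, we find that $Y_M$ has size $M^{s-1/2}$ and $Y_M^*$ has size $M^{-1/2}+M^{s-1}$. Hence
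\begin{equation}\label{Y}
Y\text{ has size }\La^{-1/8}\text{ on }X^{3/8},\qquad Y^*\text{ has size }\La^{-7/16}\text{ on }X^{7/16}\text{ and }X^{9/16}.
\end{equation}

In the next two lemmas, the pair $(f,s)$ is either $(1,\frac7{16})$ or $(\chi_\La,\frac9{16})$.

\begin{lemma}\label{lemR}
The operator $\cR=B^-[f]Y-\Sigma[fy]$ has size $\La^{-1/6}$ from $X^{1-s}$ to $X^{-s}$.
\end{lemma}

\begin{proof}
Let $\cR_M=B^-[f]Y_M-\Sigma[fy_M]$. It suffices to show that $P_{L'}\cR_MP_L$ has size
\begin{equation}\label{RM}
(LL')^{1/3}M^{-1/6}+\mathbf 1_{\{f=1\}}(L/M)^{1/2}.
\end{equation}
By Lemma \ref{lemN}, $\Sigma[fy_M]$ has size $1$. By the first order bounds, $B^-[f]Y_MP_L$ has size $1$ if $f=\chi_\La$, and size $(1+L/M)^{1/2}$ if $f=1$. This proves \eqref{RM} when $LL'>M$.

Let $LL'\le M$. Put the product of a vertex of order $r'$ in $B^-[f]$ and a vertex of order $r$ in $Y_M$ into normal order. In the term with $m$ contractions, a particle $p$ splits into $(\bb,\bc)$ with $|\bb|=m$. Then $(\bb,\bd)$ merges into a particle $e$. The input is $(p,\bd)$ and the output is $(\bc,e)$. The kernel is a constant times
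\begin{equation}\label{ker}
\beta_r\beta_{r'}\,\sigma_p\sigma_e\sum_\bb w(p,(\bb,\bc))\,w(e,(\bb,\bd))\,y_M(\omega)f(\omega'),
\end{equation}
where $\omega=\omega(p,(\bb,\bc))$ and $\omega'=\omega(e,(\bb,\bd))$. The difference $\omega-\omega'$ is the total change of $D$. Hence $|\omega-\omega'|\lesssim L+L'$ and $|\omega'|\lesssim M$.

Let $m^*$ be the odd number in $\{m,m+1\}$. For a given input, we count the triples $(\bb,\bc,e)$. If $m$ is odd, choose $(\bc,e)$ first and then $\bb$. If $m$ is even, choose $(\bb,\bar e)$ first and then $\bc$. All these tuples have odd length, and hence nonzero charge. The count is therefore $O(\fn_{m^*}(M)\,\fn_{2r-m^*}(L'))$. By Lemma \ref{lemN}, its product with $\beta_r^2$ is at most a constant times
\[
L'\ \text{ if }m^*=1,\qquad (L'M)^{2/3}\ \text{ if }1<m^*<2r-1,\qquad M\ \text{ if }m^*=2r-1 .
\]
The count for a given output is the same, with $r',L$ in place of $r,L'$. Since $|y_M|\lesssim1/M$, Schur's test gives \eqref{RM}, unless $r=r'$ and $m^*=2r-1$.

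Two terms are left. Those with $m=2r-1$ add up to $\Sigma[fy_M]$. For $m=2r-2$, $\bc=c$ and $\bd=d'$ are single particles, and there is a cancellation. The substitution $p\leftrightarrow d'$, $c\leftrightarrow e$, $\bb\to\bar\bb$ preserves $A_c^*A_e^*A_{d'}A_p$ and the product of the weights $w$. It sends $(\omega,\omega')$ to $(-\omega',-\omega)$. It also preserves $\sigma_p\sigma_e$, because $\sigma_p+\sigma_{d'}=\sigma_c+\sigma_e$. Since $y_M$ is odd and $f$ is even, we may replace $y_M(\omega)f(\omega')$ in \eqref{ker} by
\[
\tfrac12\big(y_M(\omega)f(\omega')-y_M(\omega')f(\omega)\big)=O\big((L+L')/M^2\big).
\]
Here we used $|f'(\omega)|\lesssim1/|\omega|$. The same count now gives size $(L+L')/M$, which is bounded by \eqref{RM}.
\end{proof}

\begin{lemma}\label{lemkey}
Let $\phi$ belong to the chaos of degree $n$, and let $\psi\in L^2(\mu)$. Then
\[
\big|\jb{\psi,(B^+[1-\chi_\La]+\Sigma[fy])\phi}\big|\lesssim(1+n)^c\La^{-1/8}\big(\|(D+B^+[f])\psi\|_{-3/8}+\|\psi\|_s\big)\|\phi\|_{1-s},
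\]
where the two norms involving $\psi$ are taken only over the degrees within $2R$ of $n$.
\end{lemma}

\begin{proof}
Since $B^+[1-\chi_\La]=DY-YD$, the inner product equals
\[
\jb{(D+B^+[f])\psi,Y\phi}-\jb{\psi,\cR\phi}-\jb{Y^*\psi,D\phi}.
\]
Apply \eqref{Y} and Lemma \ref{lemR}.
\end{proof}

\subsection{An a priori bound for the resolvent}
From now on, constants may depend on $z$. The exponents $c$ do not.

\begin{lemma}\label{lemap}
Let $\|g\|=1$, $\psi=(H-\bar z)^{-1}g$ and $\psi^\sharp=(D+B^+)\psi$. Then
\[
p_n:=\|\Pi_n\psi\|_{7/16}\lesssim n^c,\qquad q_n:=\|\Pi_n\psi^\sharp\|_{-3/8}\lesssim n^c .
\]
\end{lemma}

\begin{proof}
By self-adjointness, $\|\psi\|\lesssim1$. Testing against polynomials gives, in each degree,
\begin{equation}\label{eq}
\psi^\sharp=g+\bar z\psi-B^0\psi-B^-\psi .
\end{equation}
From $D\psi=\psi^\sharp-B^+\psi$ we get $L\|P_L\Pi_n\psi\|\lesssim L^{3/8}q_n+n^cL^{1/2}$. Use this for $L>L_0$, and use $\|\psi\|\lesssim1$ for $L\le L_0$. Then for any $L_0\ge1$,
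\begin{equation}\label{pn}
p_n\lesssim n^c+L_0^{7/16}+L_0^{-3/16}q_n .
\end{equation}

To estimate $B^-\psi$, take a unit vector $\phi$ in the range of $P_L\Pi_n$. Choose $\La=\La_0L^2$ with $\La_0\ge2$, and write
\[
B^+=B^+[\chi_\La]-\Sigma[y]+\big(B^+[1-\chi_\La]+\Sigma[y]\big).
\]
Put $n'=n+2R$. By \eqref{B+}, \eqref{shift} and Lemma \ref{lemkey},
\begin{align*}
|\jb{\psi,B^+\phi}|&\lesssim n^c\big(\La^{1/16}p_{n'}+\La^{-1/8}L^{9/16}(p_{n'}+q_{n'})\big)\\
&\lesssim n^cL^{5/16}\big(\La_0^{1/16}p_{n'}+\La_0^{-1/8}q_{n'}\big).
\end{align*}
Since $5/16<3/8$, we can sum over $L$. With \eqref{eq} and \eqref{B0}, this gives
\[
q_n\lesssim n^c\big(1+\La_0^{1/16}p_{n'}+\La_0^{-1/8}q_{n'}\big).
\]
Insert \eqref{pn} for $p_{n'}$. Choose first $\La_0$, and then $L_0$, to be a large constant times a large power of $n$. We obtain
\[
q_n\le Cn^c+\tfrac12\,q_{n+2R}.
\]
For fixed $N$ and $E_0$, $q_n$ grows at most polynomially in $n$, by \eqref{eq}. So the inequality can be iterated indefinitely, and $q_n\lesssim n^c$. The bound on $p_n$ follows from \eqref{pn}.
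\end{proof}

\begin{proof}[Proof of Proposition \ref{prop}]
Let $h=(H_\La-z)\phi$, and let $\psi$ be as in Lemma \ref{lemap}. By duality, we have to bound $\jb{\psi,(H-H_\La)\phi}$. We have
\[
H-H_\La=B^0+\big(B^+[1-\chi_\La]+\Sigma[y]\big)+\big(B^+[1-\chi_\La]+\Sigma[\chi_\La y]\big)^* .
\]
For the first term we use \eqref{B0}. For the second we use Lemma \ref{lemkey} with $f=1$. For the third we use Lemma \ref{lemkey} with $f=\chi_\La$, and with the roles of $\psi$ and $\phi$ exchanged. This requires a bound on
\[
(D+B^+[\chi_\La])\phi=h+z\phi-B^-[\chi_\La]\phi+\Sigma[(1+\chi_\La)y]\phi ,
\]
which is provided by \eqref{B+} with $s=9/16$ and by \eqref{shift}. Summing over the degrees and using Lemma \ref{lemap}, we get
\begin{equation}\label{almost}
|\jb{\psi,(H-H_\La)\phi}|\lesssim(\La^{-1/8}+\delta_N)\big(\|\cN^c\phi\|_{9/16}+\|\cN^ch\|\big).
\end{equation}

It remains to estimate $\|\cN^c\phi\|_{9/16}$. Let $Z=\|\cN^p\phi\|+\|\cN^ph\|$ with $p$ large. The equation $(H_\La-z)\phi=h$, together with \eqref{B+} for $s=0$, gives $\|\phi\|_1\lesssim\La^{1/2}Z$. Next, pair the equation with $\operatorname{sgn}(D)\phi$ and use \eqref{B+} for $s=1/2$. This gives
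\[
\|\phi\|_{1/2}^2\lesssim Z^2+(\log\La)^{1/2}\|\phi\|_{1/2}\,Z .
\]
By interpolation, $\|\phi\|_{7/12}\lesssim\La^{1/12}(\log\La)^{1/2}Z$. Since $\frac9{16}=\frac{27}{28}\cdot\frac7{12}$, Young's inequality gives
\[
\|\cN^c\phi\|_{9/16}\lesssim\|\phi\|_{7/12}+\|\cN^{28c}\phi\|\lesssim\La^{1/10}Z .
\]
Inserting this into \eqref{almost} completes the proof.
\end{proof}

\section{Remarks}

\noindent$\bullet$ {\bf The cubic equation on the circle.}
The condition $n_r\ge2$ is essential to the proof. For $n_r=1$, the set $\{x\cdot x'=0\}$ is a union of two lines, and the resonance function $2jl$ is small only when one of its integer factors is small. A mode then interacts mainly with boundedly many neighbours, and no averaging takes place. This is consistent with the nonlinear flow constructed in \cite{D}. We do not treat combinations of this term with higher powers on $\T$.

\medskip
\noindent$\bullet$ {\bf Small fixed coupling.}
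When $n_r=2$, Theorem \ref{thm2} allows $\lambda$ to tend to zero arbitrarily slowly. By a diagonal argument, the Ornstein--Uhlenbeck approximation also holds in the iterated limit $N\to\infty$ and then $\lambda\to0$, on any bounded range of kinetic times.

\medskip
\noindent$\bullet$ {\bf Scope.}
The theorems concern the regularization \eqref{NLS} and finite dimensional distributions. A linear counterterm $\lambda_1(N)u$ may be added, since it only changes the phase. A counterterm $\lambda_1(N)\rho_N^2u$ alters the dispersion relation near the cutoff and is not covered. The proof of Lemma \ref{lemap} uses the invariance of $\mu$ in an essential way, so we make no claim about data far from equilibrium.

\end{document}
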